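\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{dsfont}

\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\lam{\lambda}
\newcommand\Lam{\Lambda}
\newcommand\Om{\Omega}
\newcommand\gam{\gamma}
\newcommand\Gam{\Gamma}
\newcommand\sig{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\1{\mathds{1}}
\newcommand\be{\mathbf{e}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\dotprod}[2]{\langle #1 , #2 \rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Strongly aperiodic spectral sets and tiles]{Spectral sets and translational tiles can be strongly aperiodic in every dimension $d \geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B10, 52C22, 52C23}
\keywords{Fuglede's conjecture, spectral set, tiling, strong aperiodicity}

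\begin{abstract}
A convex body which is spectral, or which tiles by translations, always has a spectrum and a tiling that are lattices. We show that for general sets no trace of this symmetry need remain. For every $d \geq 3$ we construct a finite union of rational polytopes in $\R^d$ which is spectral, and none of whose spectra is invariant under any nonzero translation. We also construct a finite union of unit cubes which tiles $\R^d$ by translations, and none of whose tilings is invariant under any nonzero translation. In particular $\Z^3$ contains a strongly aperiodic tile, which is impossible in $\Z^2$.

The aperiodic tiles of Greenfeld--Tao and of OpenAI have tilings that are periodic in the directions used to store an encoding. Our main new step is to force the storage direction to vary from place to place.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A bounded measurable set $\Om \subset \R^d$ of positive measure is called \emph{spectral} if $L^2(\Om)$ has an orthogonal basis of the form
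\[
\{e_\lam\}_{\lam \in \Lam}, \quad e_\lam(x) = e^{2\pi i \dotprod{\lam}{x}}.
\]
The set $\Lam \subset \R^d$ is then a \emph{spectrum} for $\Om$. A \emph{tiling} by $\Om$ is a set $A \subset \R^d$ such that the translates $\Om + a$, $a \in A$, cover almost every point exactly once.

Fuglede \cite{Fug74} proved that a lattice is a spectrum for $\Om$ exactly when its dual lattice is a tiling. He conjectured that, with no assumption of periodicity, $\Om$ has a spectrum exactly when it has a tiling. This is false in general \cite{Tao04, KM06}, even in the plane \cite{Zha26}. Lev and Matolcsi \cite{LM22} proved it for convex bodies, in a strong form which incorporates the Venkov--McMullen theorem \cite{Ven54, McM80}: a convex body with a spectrum or a tiling has both, and both may be taken to be lattices.

How much of this symmetry survives without convexity? Call a vector $h$ a \emph{period} of a set $\Lam$ if $\Lam + h = \Lam$, and call $\Lam$ \emph{periodic} if its periods contain a lattice of full rank. The least one could hope for is that every spectral set has some spectrum, and every tile some tiling, with a single nonzero period. We show that both statements fail.

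\begin{thm}
\label{thmS}
For every $d \geq 3$ there is a spectral set $\Om \subset \R^d$, which is a finite union of convex polytopes with rational vertices, such that no spectrum of $\Om$ has a nonzero period.
\end{thm}

\begin{thm}
\label{thmT}
For every $d \geq 3$ there is a finite set $F \subset \Z^d$ which tiles $\Z^d$ by translations, such that no tiling of $\R^d$ by $F + [0,1]^d$ has a nonzero period. In particular, no tiling of $\Z^d$ by $F$ has a nonzero period.
\end{thm}

Sets with these properties are said to be \emph{strongly aperiodic}.

\subsection{}
In dimension one, all tilings by a bounded region are periodic \cite{LW96}, and so are all spectra of a bounded measurable set. The latter was proved by Bose and Madan \cite{BM11} for finite unions of intervals, and by Iosevich and Kolountzakis \cite{IK13} in general. Bhattacharya \cite{Bha20} proved that every finite tile of $\Z^2$ has a periodic tiling (see also \cite{GT21}). So the range of dimensions in Theorem \ref{thmT} cannot be enlarged. In any dimension, the indicator function of a tiling of $\Z^d$ is a finite sum of functions each of which has a nonzero period \cite{KS20, GT21}.

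Greenfeld and Tao \cite{GT24} constructed, in high dimensions, a tile with no periodic tiling. They later proved that tiling by one tile is undecidable \cite{GT25}. The first result was brought down to $\Z^3$ by OpenAI \cite{Ope26}, and the second by Demaine and Langerman \cite{DL26}. In all these works a puzzle is encoded in a group $\Z^2 \times G_0$ with $G_0$ finite, and this group is then written as a quotient of $\Z^d$. The resulting tilings are invariant under the kernel of the quotient map, so they do have nonzero periods. It is pointed out in \cite{Ope26} that the absence of individual periods is not obtained there.

A set as in Theorem \ref{thmS} cannot be a union of lattice cubes. Indeed, if $F + [0,1]^d$ is spectral for a finite set $F \subset \Z^d$, then it has a $\Z^d$-periodic spectrum \cite[Section 4]{KM06}. Our sets are not connected, and we make no claim about spectral sets in the plane.

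\subsection{}
We describe the idea for $d=3$, with coordinates $(x,y_1,y_2)$. We build two systems of conditions. The first stores its data in the direction $y_1$ and forces aperiodicity in the variables $(x,y_2)$. The second stores its data in the direction $y_2$ and forces aperiodicity in $(x,y_1)$. The two cannot operate in the same plane $x = \text{const}$, since each destroys the periodicity that the other needs for storage.

We therefore give each system an idle state, in which it is periodic, and a switch. The switch forces the system to be at work somewhere, but lets it be idle for most residues of $x$ modulo a prime $P$. The two systems can then take turns. The intersection of their solutions satisfies both lists of conditions in a suitable averaged sense, and these averaged conditions exclude every period.

The encoding of a single system is adapted from \cite{Ope26}. We take from there the use of channels with coprime orders, the reading of a symbol as a dependence on an input digit, the cycle and activation tiles, and the seeds. The rule that we encode is a variant, with three directions only, of the $p$-adic Sudoku of \cite{GT24, GT25}. The new ingredients are the switch, the crossing of several systems, and the whole of the spectral side, where each tile is replaced by a dual subset of a torus.

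Merging several conditions into one by stacking goes back to \cite{KM06, GT24}. For spectra it needs a new argument here, since there is no common direction of periodicity in which to stack. That argument rests on the spectral gap property \cite{Kol00}, which also underlies the weak tiling theorem of \cite{LM22}. It was observed in \cite[Section 3]{LM22} that a spectral set cannot have a hole which its translates are unable to fill. We use holes that can be filled in just one way to force all spectra into a lattice, in analogy with the rigid tiles of \cite{GT24}.

\subsection{}
Section \ref{secP} contains preliminary lemmas. In Section \ref{secR} we introduce the rule and show that it has no periodic solution. In Section \ref{secE} we encode it, both in tilings and in spectra. In Section \ref{secT} we cross the systems and prove Theorem \ref{thmT}, and in Section \ref{secS} we prove Theorem \ref{thmS}.

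\section{Preliminaries}
\label{secP}

\subsection{Notation}
We write $\T = \R/\Z$, $\Z_N = \Z/N\Z$ and $e(t) = e^{2\pi i t}$. The standard basis vectors are denoted by $\be_i$. We write $A \oplus B$ for $A+B$ when all the sums $a+b$ are distinct. The letter $m$ stands for Lebesgue measure on $\R^d$, and for Haar probability measure on a compact group. We do not distinguish between measurable sets that differ by a null set.

\subsection{Spectra}
Let $G$ be $\T^d$ or $\T^{d-1} \times \Z_N$. A spectrum for $\Om \subset G$ is a set of characters which forms an orthogonal basis in $L^2(\Om)$. For a bounded function $g$ on the dual group, let $\Pi_g$ be the operator on $L^2(G)$ that multiplies Fourier coefficients by $g$, and put $\Pi_\Lam = \Pi_{\1_\Lam}$. We use $\1_\Om$ also for the operator of multiplication by $\1_\Om$. Then $\Lam$ is a spectrum for $\Om$ if and only if
\begin{equation}
\label{eqPars}
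\1_\Om \, \Pi_\Lam \, \1_\Om = m(\Om) \, \1_\Om.
\end{equation}
Indeed, this is Parseval's identity for the unit vectors $m(\Om)^{-1/2} e_\lam$, and unit vectors satisfying Parseval's identity form an orthonormal basis.

\begin{lem}
\label{lemFib}
Suppose that $\Lam \subset \Z^{d-1} \times \Z_N$ has exactly $S$ points in each fiber $\{n\} \times \Z_N$, and that $E \subset \T^{d-1} \times \Z_N$ has measure $S/N$. If $\Lam$ is orthogonal in $L^2(E)$, then it is a spectrum for $E$.
\end{lem}

\begin{proof}
Bessel's inequality gives $\sum_{\lam \in \Lam} |\widehat{\1}_E(\mu - \lam)|^2 \leq m(E)^2$ for every character $\mu$. The sum of the left hand side over the $N$ points $\mu$ of a fiber is $S \, m(E) = N m(E)^2$. So equality always holds, and every character lies in the closed span of $\Lam$ in $L^2(E)$.
\end{proof}

Let $\Lam \subset \Z^{d-1} \times \Z_N$, and let $\widetilde\Lam$ be its preimage in $\Z^d$. For $f \in L^2(\T^d)$ and $0 \leq u < 1$, define a function on $\T^{d-1} \times \Z_N$ by $f_u(\theta,\kappa) = f(\theta, (\kappa+u)/N)$. Then
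$\widehat f(n,y) = \int_0^1 e(-yu/N) \, \widehat{f_u}(n, y \bmod N) \, du$,
and Parseval's identity in the variable $u$ gives
\begin{equation}
\label{eqLay}
\sum_{\lam \in \widetilde\Lam} |\widehat f(\lam)|^2 = \int_0^1 \sum_{\lam \in \Lam} |\widehat{f_u}(\lam)|^2 \, du.
\end{equation}

\subsection{Spectral gaps}
For a bounded function $g$ on $\Z^d$ we consider the distribution $K_g = \sum g(\lam) e_\lam$ on $\T^d$, so that $\Pi_g f = K_g \ast f$. We put $K_\Lam = \sum_{\lam \in \Lam} e_\lam$. This also defines a tempered distribution when $\Lam$ is a spectrum of a set in $\R^d$, since spectra are uniformly discrete. The next lemma is a form of the spectral gap property of \cite{Kol00}.

\begin{lem}
\label{lemGap}
Let $\Lam$ be a spectrum for a set $\Om$ in $\R^d$ or $\T^d$, and let $V \subset \Om$ be open. Then $K_\Lam = m(\Om) \delta_0$ in $V - V$. Conversely, if $V \subset \T^d$ is open, $\Lam \subset \Z^d$, and $K_\Lam = \rho \, \delta_0$ in $V-V$, then $\1_V \Pi_\Lam \1_V = \rho \, \1_V$.
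\end{lem}

\begin{proof}
If $\psi \in C_c^\infty(V)$, then $K_\Lam \ast \psi = \sum \widehat\psi(\lam) e_\lam$ equals $m(\Om) \psi$ in $V$. Now let $\psi$ tend to a unit mass at a point of $V$. For the converse, note that $K_\Lam \ast \psi = \rho \psi$ in $V$ for all such $\psi$, and that they are dense in $L^2(V)$.
\end{proof}

Given integers $S_i \mid N_i$, put
\begin{equation}
\label{eqB}
B_i = \{0, S_i, 2S_i, \dots, N_i - S_i\} \, \be_i, \quad
Z_i = (N_i^{-1}\Z \setminus S_i^{-1}\Z)/\Z \subset \T.
\end{equation}
The trigonometric polynomial $K_{B_i}(\theta)$ depends only on $\theta_i$. Its zeros are the points of $Z_i$, and they are simple. Also, if $A \oplus B_i = \Z^d$ then $N_i \be_i$ is a period of $A$, as we see by convolving with $\delta_0 - \delta_{S_i \be_i}$.

\begin{lem}
\label{lemZero}
Let $g$ be a bounded function on $\Z^d$, let $J$ be a set of indices, and let $g'$ be the convolution of $g$ with all the functions $\1_{B_i}$, $i \in J$. If the restriction of $K_g$ to an open set $U$ is supported in $\bigcup_{i \in J} \{\theta_i \in Z_i\}$, then $K_{g'} = 0$ in $U$.
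\end{lem}

\begin{proof}
Let $\psi \in C_c^\infty(U)$. Then $\psi K_g = K_h$ with $h$ bounded. This distribution has finite order and is supported on the zero set of $\prod_{i \in J} K_{B_i}$, so it is annihilated by some power of this product. If $T$ is a translation and $|z|=1$, then a bounded function annihilated by $(T-z)^2$ is already annihilated by $T-z$, for otherwise it would grow linearly. Since the zeros are simple, the first power of the product annihilates $K_h$. Hence $\psi K_{g'} = 0$.
\end{proof}

\subsection{Cavities and keys}
Let $\Om' \subset \R^d$, $d \geq 2$, be a bounded open set. Let $R_1, \dots, R_n$ be open boxes of equal volume, with disjoint closures contained in $\Om'$, and with diameters smaller than that of every connected component of $\Om'$. Let $R'_i$ be translates of $R_i$ whose closures are disjoint from each other and from the closure of $\Om'$. We put
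\begin{equation}
\label{eqCav}
\Om = \Big( \Om' \setminus \bigcup_i \overline{R_i} \Big) \cup \bigcup_i R'_i,
\end{equation}
and we call the $R_i$ \emph{cavities} and the $R'_i$ \emph{keys}.

\begin{lem}
\label{lemCav}
If $x \in R_i$, $y \in \Om$ and $x - y \notin \Om - \Om$, then translation by $x-y$ maps some key exactly onto $R_i$.
\end{lem}

\begin{proof}
Let $U$ be the component of $\Om$ containing $y$. The set $U + (x-y)$ is open and connected, contains $x$, and is disjoint from $\Om$. Every point of the boundary of $R_i$ is a limit of points of $\Om$, so this set misses the boundary and is contained in $R_i$. Removing the closed boxes does not disconnect any component of $\Om'$ or change its diameter. Hence $U$ is a key, and equality of volumes finishes the proof.
\end{proof}

\section{A rule with no periodic solution}
\label{secR}

In this section we describe a finite rule, imposed on three sequences, which forces them to have a $p$-adic structure.

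\subsection{}
Fix a prime $p \geq 5$. A \emph{symbol} is a pair $(\alpha,\beta)$, where $\alpha \in \Z_p$, $\beta$ is a unit in $\Z_{p^2}$, and $\beta \equiv \alpha \pmod p$ whenever $\alpha \neq 0$. Let $\Sigma$ be the set of symbols. A triple of symbols $(\alpha_i,\beta_i)$, $i=1,2,3$, is \emph{legal} if the following conditions hold, the last one for every ordering of the indices.
\begin{enumerate}
\item[(R1)] $\alpha_1 + \alpha_2 + \alpha_3 = 0$.
\item[(R2)] If $\beta_1 + \beta_2 + \beta_3$ is divisible by $p$, then it is divisible by $p^2$.
\item[(R3)] If $\beta_1 + \beta_2 \equiv pq \pmod{p^2}$ with $p \nmid q$, and $\beta_3 \not\equiv \pm\beta_1 \pmod p$, then $\beta_3 \equiv -q \pmod p$.
\end{enumerate}
Let $r$ be a nonzero rational number with denominator prime to $p$, and let $p^\nu$ be the largest power of $p$ dividing it. The \emph{symbol of $r$} is $(r \bmod p, \ p^{-\nu} r \bmod p^2)$.

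\begin{lem}
\label{lemLegal}
If three such numbers add up to zero, then their symbols form a legal triple.
\end{lem}

\begin{proof}
Condition (R1) is clear. If the three exponents $\nu$ are equal, then the $\beta_i$ add up to zero modulo $p^2$. In this case (R2) holds and the hypothesis of (R3) cannot occur.

Otherwise two exponents are equal and the third is larger. The first two values of $\beta$ are then opposite modulo $p$, so the sum of all three is not divisible by $p$, and (R2) is void. Under the hypothesis of (R3), the pair with the smaller exponent must be $\{1,2\}$. The third exponent is then larger by exactly one, and $\beta_3 \equiv -q \pmod p$.
\end{proof}

\subsection{}

\begin{lem}
\label{lemRule}
Let $f_i = (\alpha_i,\beta_i) : \Z \to \Sigma$, $i=1,2,3$, be such that the triple $(f_1(n_1), f_2(n_2), f_3(n_3))$ is legal whenever $n_1+n_2+n_3=0$. If the functions $\alpha_i$ are not all constant, then none of the $f_i$ is periodic.
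\end{lem}

\begin{proof}
By (R1) the $\alpha_i$ are affine functions with a common slope $\lam \in \Z_p$, and $\lam \neq 0$ by assumption. We claim that for every $\nu \geq 0$ there are integers $a_1,a_2,a_3$ with sum zero, such that the functions $g_i(n) = \beta_i(a_i + p^\nu n)$ satisfy
\begin{equation}
\label{eqInd}
g_i(n) \equiv \lam n \pmod p \quad \text{whenever } p \nmid n.
\end{equation}
For $\nu = 0$ it is enough to choose the $a_i$ with $\alpha_i(a_i)=0$.

Suppose that \eqref{eqInd} holds for some $\nu$. Call an integer \emph{good} if it is not divisible by $p$. By (R2) we have
\begin{equation}
\label{eqAdd}
g_1(n_1) + g_2(n_2) + g_3(n_3) = 0 \quad \text{in } \Z_{p^2}
\end{equation}
for good integers with sum zero. Comparing two such identities gives
\[
g_1(n+h) - g_1(n) = g_2(l+h) - g_2(l)
\]
whenever $n$, $n+h$, $l$, $l+h$ and $n+l+h$ are good. As $p \geq 5$, a single $l$ can serve any two admissible values of $n$. So the left hand side is a function of $h$ alone, and by symmetry we get the same function from $g_2$ and $g_3$. This function is additive, since for any $h,h'$ there is $n$ such that $n$, $n+h$, $n+h+h'$ are good.

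It follows that $g_i(n) = \lam' n + \mu_i$ for good $n$, where $\lam' \equiv \lam$ and $\mu_i \equiv 0$ modulo $p$, and $\sum \mu_i = 0$ by \eqref{eqAdd}. By adding to the $a_i$ suitable multiples of $p^{\nu+1}$ with sum zero, we may assume that all $\mu_i = 0$.

Now let $n$ be good. Choose a good $n_1$ with $\lam n_1 \not\equiv \pm g_3(pn) \pmod p$, and let $n_2 = -n_1 - pn$. Then $g_1(n_1) + g_2(n_2) = -\lam' pn$, so (R3) gives $g_3(pn) \equiv \lam n \pmod p$. The same holds for $g_1$ and $g_2$. This proves the claim for $\nu+1$.

Finally, suppose that $f_i$ has the period $p^\nu h$, with $h$ good. Then $h$ is a period of the function $g_i$ in \eqref{eqInd}. Taking $n$ such that $n$ and $n+h$ are good, we get $\lam h \equiv 0 \pmod p$, a contradiction.
\end{proof}

\section{Encoding the rule in tilings and in spectra}
\label{secE}

In this section we turn the rule into a finite list of conditions on a subset of $\Z^{d-1} \times \Z_N$. Each condition comes in two forms, one about tilings and one about spectra. The main result is Theorem \ref{thmE}.

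\subsection{}
We shall need $d-1$ copies of the construction, which we call \emph{systems}, and we choose their parameters together. Take distinct odd primes $a^{(1)}, \dots, a^{(d-1)}$, and a prime $P$ larger than their sum. Take pairwise disjoint sets $X_1, \dots, X_{d-1} \subset \Z_P$ such that
\[
0 < |X_j| < a^{(j)}, \quad |X_j| \equiv P \pmod{a^{(j)}}.
\]
Every further prime is chosen to be odd and different from all the primes chosen earlier, for any of the systems. We now fix $j$ and drop it from the notation.

A system has six \emph{channels} $\gam = 1, \dots, 6$. Put $a_6 = a^{(j)}$. Choose primes $a_1, \dots, a_5$, then a prime $p > a_4 a_5$, and then primes $b_1, \dots, b_6 > \max\{p,P\}$. Let
\[
P_1 = P_2 = P_3 = 1, \quad P_4 = P_5 = p, \quad P_6 = P, \quad D = \prod_\gam a_\gam b_\gam.
\]
The channels have disjoint sets $L_\gam$ of \emph{labels}. For $\gam \leq 3$ the set $L_\gam$ is a copy of $\Sigma \cup \{\ast\}$, where $\ast$ is the \emph{idle} label. Each of the other channels has a single label. Channels $4$ and $5$ will keep the $\alpha_i$ from being constant, and channel $6$ is the switch. For each label $\sig$ choose a prime $s_\sig > D$, and put
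\[
S = \prod_\sig s_\sig, \quad M = PpS, \quad M_\gam = P_\gam S, \quad N = SMD.
\]
Let $k$ be the least common multiple of the numbers $N$ of all the other systems. Then $P \mid k$, and $k/P$ is prime to $N$.

We work in the group
\[
\Gam = \Z^{d-1} \times \Z_{SM} \times \Z_D \cong \Z^{d-1} \times \Z_N.
\]
Its elements are written as $(n,\xi,c)$, where $n = (x,y,n')$ and $n' \in \Z^{d-3}$. We let $c_\gam = c \bmod a_\gam b_\gam$, and we let $\eta_\gam$ be the character $e(c_\gam/a_\gam b_\gam)$ of $\Gam$. We also put
\[
\Gam_0 = \Z^{d-1} \times \Z_S, \quad \pi : \Gam \to \Gam_0, \quad \pi(n,\xi,c) = (n, \xi \bmod S).
\]
For each label $\sig$, let $u_\sig$ be an element of order $s_\sig$ in $\{0\} \times \Z_S$.

A \emph{test} is a pair $(F,E)$, where $F \subset \Gam$ has $N/S$ elements and $E \subset \widehat\Gam$ has measure $S/N$. A set $\Lam \subset \Gam$ passes the \emph{tiling form} of the test if $\Lam \oplus F = \Gam$, and the \emph{spectral form} if it is a spectrum for $E$. Given a family of tests, a \emph{tiling solution} or a \emph{spectral solution} is a set that passes all of them in the respective form.

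\begin{thm}
\label{thmE}
There is a finite family of tests, and for each $k\Z^2$-periodic function $\zeta: \Z^2 \to \Z$ there is a set $\Lam[\zeta] \subset \Gam$, with the following properties.
\begin{enumerate}
\item[(a)] $\Lam[\zeta]$ is both a tiling solution and a spectral solution.
\item[(b)] The fiber of $\Lam[\zeta]$ over $(x,y,n')$ equals the fiber of $\Lam[0]$ over $(x, y - \zeta(x,y), 0)$. If $x \bmod P \notin X$, it depends only on $x \bmod N$.
\item[(c)] Every period $(n,\xi,c)$ of a tiling solution, or of a spectral solution, has $x=y=0$.
\end{enumerate}
\end{thm}

\subsection{}
We first construct $\Lam[\zeta]$. Every integer larger than the product of two distinct primes is a sum of nonnegative multiples of them. So we can choose a permutation $\tau$ of $\Z_M = \Z_P \times \Z_p \times \prod \Z_{s_\sig}$ which acts on each factor separately, as follows:
\begin{itemize}
\item on $\Z_P$, it fixes each point of $X$, and its other cycles have length $a_6$;
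\item on $\Z_p$, its cycles have length $a_4$ or $a_5$;
\item on $\Z_{s_\sig}$, where $\sig \in L_\gam$, its cycles have length $a_\gam$ or $b_\gam$.
\end{itemize}
Then $\tau^D$ is the identity. Let $Y_\gam \subset \Z_{P_\gam}$ be the union of the cycles whose length is not $a_\gam$. Thus $Y_\gam = \Z_1$ for $\gam \leq 3$, the sets $Y_4$ and $Y_5$ partition $\Z_p$, and $Y_6 = X$.

For $\sig \in L_\gam$ we choose a function $g_\sig : \Z_{M_\gam} \to \Z_{a_\gam b_\gam}$ in the following way. Where $\omega \bmod P_\gam \in Y_\gam$, the value $g_\sig(\omega)$ depends only on $\omega \bmod s_\sig$. Under $\tau$ it increases by $b_\gam$ along the cycles of length $a_\gam$, and by $a_\gam$ along the cycles of length $b_\gam$. Elsewhere $g_\sig(\omega)$ depends only on $\omega \bmod P_\gam$, which lies on a cycle of length $a_\gam$, and it increases by $b_\gam$ under $\tau$. Notice that the increment $g_\sig(\tau\omega) - g_\sig(\omega)$ is constant along every orbit of $\tau$.

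Consider the linear forms and vectors
\begin{gather*}
\ell_1 = y, \quad \ell_2 = y - x, \quad \ell_3 = x - 2y, \\
v_1 = (1,0), \quad v_2 = (1,1), \quad v_3 = (2,1).
\end{gather*}
The map $(\ell_1,\ell_2,\ell_3)$ is a bijection from $\Z^2$ onto the integer triples with sum zero, and $v_i$ generates the kernel of $\ell_i$. We regard $\Z^2$ as the subgroup $n'=0$ of $\Z^{d-1}$, and we put
\[
w_\gam = k v_\gam \quad (\gam \leq 3), \qquad w_4 = w_5 = k v_1, \qquad w_6 = (k/P) v_1.
\]
The first coordinate $\eps_\gam$ of $w_\gam$ is prime to $M_\gam D$.

To each $n = (x,y,n')$ we attach labels $\sig_\gam(n) \in L_\gam$. There is no choice if $\gam \geq 4$. If $x \bmod P \notin X$, the first three labels are idle. Otherwise they are the symbols of
\[
\ell_1 + \tfrac13, \quad \ell_2 + \tfrac13, \quad \ell_3 - \tfrac23,
\]
where the forms are evaluated at $(x, y - \zeta(x,y))$. In the latter case the triple is legal by Lemma \ref{lemLegal}, and $\alpha_1 - \alpha_2 = x \bmod p$. In all cases $\sig_\gam(n + w_\gam) = \sig_\gam(n)$.

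For $n \in \Z^{d-1}$ and $0 \leq t < S$, define $\omega \in \Z_M$ by $\omega \equiv x \pmod{Pp}$ and $\omega \equiv x + t \pmod S$. We let $\Lam[\zeta]$ consist of the points $(n,\xi,c)$ given by
\begin{equation}
\label{eqModel}
\xi = t + S \, \tau^{-x}(\omega), \qquad c_\gam = g_{\sig_\gam(n)}(\omega \bmod M_\gam) \quad (1 \leq \gam \leq 6).
\end{equation}
Property (b) is immediate from the definition.

\subsection{}
The first test is the \emph{graph test}. Its tile is $F_0 = \ker \pi$, and its set $E_0$ is the subgroup $\widehat\Gam_0$ of $\widehat\Gam$. In either form it says that $\pi$ maps $\Lam$ bijectively onto $\Gam_0$. The set $\Lam[\zeta]$ passes it.

From now on we consider only sets that pass the graph test. For these, orthogonality is enough for the spectral form of any test, by Lemma \ref{lemFib}. We write $c(n,t)$ and $c_\gam(n,t)$ for the coordinates of the point of $\Lam$ over $(n,t) \in \Gam_0$. A label $\sig \in L_\gam$ is said to be \emph{active at $n$} if $c_\gam((n,t) + u_\sig) \neq c_\gam(n,t)$ for some $t$.

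Let $\gam_1, \dots, \gam_r$ be distinct channels, indexed cyclically, and let $u_1, \dots, u_r \in \Gam_0$. We allow two cases. Either $r=1$, and $u_1$ is some $u_\sig$ or has infinite order; or $r \geq 2$, and $u_i = u_{\sig_i}$ with $\sig_i \in L_{\gam_i}$. Lift $u_i$ to an element $\tilde u_i \in \Gam$ with $c=0$, and let
\[
U_i = \{\chi \in \widehat\Gam_0 : \chi(u_i) = e(\theta) \text{ for some } 0 \leq \theta < 1/S\}.
\]
The \emph{exclusion test} for these data is given by
\[
F = \Big\{ h - \sum_{i \,:\, c_{\gam_i}(h) \neq 0} \tilde u_{i+1} \ : \ h \in \ker\pi \Big\}, \qquad
E = \Big\{ \chi \prod_{i \,:\, \chi \in U_{i+1}} \eta_{\gam_i} \ : \ \chi \in \widehat\Gam_0 \Big\}.
\]

\begin{lem}
\label{lemExc}
If $\Lam$ passes either form of this test, then there is no $z \in \Gam_0$ such that
\begin{equation}
\label{eqExc}
c_{\gam_i}(z + u_1 + \dots + u_r) \neq c_{\gam_i}(z) \quad \text{for all } i.
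\end{equation}
Conversely, $\Lam$ passes both forms if $r=1$ and $c_{\gam_1}$ is invariant under $u_1$. It also passes both forms if $r \geq 2$, each $c_{\gam_i}$ is invariant under $u_l$ for $l \neq i$, and the labels $\sig_1, \dots, \sig_r$ are never active at the same point.
\end{lem}

\begin{proof}
We begin with the tiling form. For $q \in \Z_D$, let $u(q)$ be the sum of the $u_{i+1}$ over those $i$ for which $q_{\gam_i} \neq 0$. Consider the representations of a point over $z \in \Gam_0$ as a sum of elements of $\Lam$ and $F$. The $\Z_D$-coordinate $q$ of the element of $F$ determines the element of $\Lam$, which lies over $z + u(q)$, and then the coordinate $\xi$ can be matched in exactly one way. So $\Lam \oplus F = \Gam$ if and only if
\[
q \mapsto q + c(z + u(q))
\]
is a permutation of $\Z_D$ for every $z$.

If \eqref{eqExc} holds, then $0$ and $c(z) - c(z + \sum u_i)$ have the same image. Under the converse hypotheses, the $\gam_i$-component of $c(z+u(q))$ depends only on $q_{\gam_{i-1}}$, and for at least one $i$ it is constant. Starting from this $i$ and going around the cycle, we recover all the $q_{\gam_i}$ from the image of $q$. Then $u(q)$ is known, and hence so is $q$.

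For the spectral form, let $\lam$ be the difference of two distinct points of $\Lam$, so that $\pi(\lam) \neq 0$. The inner product of the two characters in $L^2(E)$ is a constant multiple of
\[
\int_{\widehat\Gam_0} \chi(\pi(\lam)) \prod_i \big( 1 + (\eta_{\gam_i}(\lam) - 1) \1_{U_{i+1}}(\chi) \big) \, d\chi.
\]
This is zero unless $\pi(\lam) = \sum m_i u_i$ for some integers $m_i$. In that case, since the variables $\chi(u_i)$ are independent, it equals
\begin{equation}
\label{eqProd}
\prod_i \Big( \1[m_{i+1} u_{i+1} = 0] + (\eta_{\gam_i}(\lam) - 1) \int_{U_{i+1}} \chi(u_{i+1})^{m_{i+1}} \, d\chi \Big).
\end{equation}
The integral of $\chi(u_i)$ over $U_i$ is $1/s_\sig$ if $u_i = u_\sig$, and is $\int_0^{1/S} e(\theta) \, d\theta$ otherwise. It is never zero, so \eqref{eqExc} contradicts orthogonality.

Assume now the converse hypotheses. If $m_i u_i = 0$ for some $i$, then there is such an $i$ with $m_{i+1}u_{i+1} \neq 0$. Then $\eta_{\gam_i}(\lam) = 1$, and the $i$-th factor in \eqref{eqProd} vanishes. Otherwise all $m_i u_i \neq 0$. By hypothesis $\eta_{\gam_i}(\lam) = 1$ for some $i$, and again the $i$-th factor vanishes.
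\end{proof}

We include in our family the tests with $r=1$ which say that $c_\gam$ is invariant under each of the elements
\begin{equation}
\label{eqInv}
u_\sig \quad (\sig \notin L_\gam), \qquad z_\gam := P_\gam (w_\gam, -\eps_\gam), \qquad z_\gam + (k\be, 0),
\end{equation}
where $\be$ runs over the basis vectors of the coordinates $n'$. We call them the \emph{invariance tests}. The set $\Lam[\zeta]$ passes them, since these translations change neither the label $\sig_\gam$ nor the residues of $\omega$ on which $g_{\sig_\gam}$ depends.

We also include the exclusion tests for the following lists of labels:
\begin{enumerate}
\item[(i)] each triple in $L_1 \times L_2 \times L_3$ which is neither legal nor entirely idle;
\item[(ii)] for $\gam = 4,5$, the label of channel $\gam$ together with any two symbols in $L_1$ and $L_2$ such that $\alpha_1 - \alpha_2 \notin Y_\gam$;
\item[(iii)] the idle label of channel $1$ together with the label of channel $6$.
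\end{enumerate}
In $\Lam[\zeta]$, the only label of channel $\gam$ that can be active at $n$ is $\sig_\gam(n)$, and it is active exactly when $x \bmod P_\gam \in Y_\gam$. So $\Lam[\zeta]$ passes these tests too.

Conversely, suppose that $\Lam$ passes these tests and the invariance tests. Then the labels of such a list are never all active at one point. Indeed, different channels depend on disjoint sets of digits of $t$, so the witnesses to activity could be combined into a point $z$ satisfying \eqref{eqExc}.

\subsection{}
The remaining tests force labels to be active. Fix a channel $\gam$, and write $a,b,w,\eps$ for $a_\gam, b_\gam, w_\gam, \eps_\gam$. The elements $h_1 = \eps b$ and $h_2 = \eps a$ of $\Z_{ab}$ have orders $a$ and $b$. Put $\vartheta_i = h_i/ab \in \T$, and define
\begin{align*}
A &= \{(0,c) : c \in \Z_{ab} \setminus \{h_1,h_2\}\} \cup \{(-1,0), (1,h_1+h_2)\}, \\
A^* &= \{(\vartheta,0) : \vartheta \in (D^{-1}\Z/\Z) \setminus \{\vartheta_1,\vartheta_2\}\} \cup \{(0,1), (\vartheta_1+\vartheta_2,-1)\}.
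\end{align*}
For both $i=1$ and $i=2$, the maps
\begin{equation}
\label{eqBij}
(\nu,c) \mapsto c - \nu h_i, \qquad (\vartheta,\nu) \mapsto \vartheta + \nu\vartheta_i
\end{equation}
are bijections from $A$ onto $\Z_{ab}$, and from $A^*$ onto $D^{-1}\Z/\Z$.

The \emph{activation test} of channel $\gam$ is the following pair. The set $F$ consists of all $(n,\xi,c)$ such that
\[
n = (\nu + Di) w, \quad 0 \leq i < M_\gam, \quad (\nu,c_\gam) \in A, \quad \xi \equiv 0 \pmod{SM_\gam}.
\]
The set $E$ consists of all the characters $e(\dotprod{\theta}{n}) \, \psi(\xi) \, \eta_\gam^\nu$, where $\psi$ is any character of $\Z_{SM_\gam}$, and
\[
\dotprod{\theta}{w} \in \vartheta + [0, 1/DM_\gam) \quad \text{for some } (\vartheta,\nu) \in A^*.
\]
We have $|F| = MD = N/S$ and $m(E) = S/N$. We add these six tests to the family, which is now complete.

\begin{lem}
\label{lemAct1}
The set $\Lam[\zeta]$ passes both forms of the activation test.
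\end{lem}

\begin{proof}
Fix $n_0$, and a residue $\xi_0 = t + Sz$ modulo $SM_\gam$, where $0 \leq t < S$. Consider the points of $\Lam[\zeta]$ with $n = n_0 + lw$ and $\xi \equiv \xi_0$. By \eqref{eqModel}, such a point exists for a given $l$ if and only if $\omega \equiv \tau^x(z) \pmod{M_\gam}$, and it is then unique.

When $l$ increases by one, $\omega$ increases by $\eps$, while $\tau^x(z)$ depends only on $l \bmod D$. So the set $J$ of the values $l$ that occur meets each residue class modulo $D$ in exactly one class modulo $DM_\gam$. The label $\sig = \sig_\gam(n)$ does not depend on $l$, and hence
\[
c_\gam = g_\sig(\tau^x(z)) = c_0 + l h_i \qquad (l \in J),
\]
where $c_0$ and $i \in \{1,2\}$ do not depend on $l$.

Now $J \oplus D\{0, \dots, M_\gam - 1\} = \Z$ and $D h_i = 0$. Thus adding these multiples of $D$ to the pairs $(l,c_\gam)$ produces the full graph $\{(l, c_0 + l h_i) : l \in \Z\}$. This graph tiles $\Z \times \Z_{ab}$ with $A$, by \eqref{eqBij}. Since $F$ is invariant under the subgroup where $n$, $c_\gam$ and $\xi \bmod SM_\gam$ vanish, the tiling form follows.

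Two distinct points of $\Lam[\zeta]$ are orthogonal in $L^2(E)$ unless they belong to one and the same family of the kind just considered. If they do, let $l \neq 0$ be the difference of their parameters. Their inner product is then a constant multiple of
\[
\sum_{(\vartheta,\nu) \in A^*} e(l(\vartheta + \nu\vartheta_i)) \cdot \int_0^{1/DM_\gam} e(l\theta) \, d\theta.
\]
By \eqref{eqBij} the sum vanishes unless $D \mid l$. In that case $DM_\gam \mid l$, and the integral vanishes.
\end{proof}

\begin{lem}
\label{lemAct2}
Suppose that $\Lam$ passes the invariance tests, and the activation test of channel $\gam$, in either form. Then every line $n_0 + \Z w_\gam$ contains a point at which some label of $L_\gam$ is active.
\end{lem}

\begin{proof}
Suppose not. By \eqref{eqInv}, the value $c_\gam(n_0 + lw, t)$ then does not depend on $t$, and is $P_\gam$-periodic in $l$. Let $\mu_l = e(c_\gam(n_0 + lw,t)/ab)$, and let $\mu$ be the sum of the $\mu_l$ over a period. We claim that $\mu = 0$.

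In the tiling form, we sum $\eta_\gam$ over the fiber of $\Gam$ above $n_0$, using $\Gam = \Lam \oplus F$. Since $P_\gam$ divides $M_\gam$ and is prime to $D$, this gives
\[
0 = \mu \sum_{(\nu,c) \in A} e(c/ab) = \mu \, (1 - e(\vartheta_1))(1 - e(\vartheta_2)),
\]
and so $\mu = 0$.

In the spectral form, let $\varphi$ be the indicator function of $[0,1/DM_\gam)$ on $\T$. Both $(0,0)$ and $(0,1)$ belong to $A^*$. For $\nu = 0,1$, consider the function on $\widehat\Gam$ which equals $e(\dotprod{\theta}{n_0}) \varphi(\dotprod{\theta}{w})$ at the characters $e(\dotprod{\theta}{n}) \eta_\gam^\nu$, and is zero elsewhere. These two functions have disjoint supports in $E$, so Parseval's identity gives
$\sum_{l \in \Z} |\widehat\varphi(l)|^2 \mu_l = 0$.
The translates of $\varphi$ by the points of $P_\gam^{-1}\Z/\Z$ have disjoint supports. Hence $|\widehat\varphi|^2$ has the same sum over every residue class modulo $P_\gam$, and again $\mu = 0$.

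Write $\mu = \sum_{i \in \Z_b} \Theta_i \, e(i/b)$, where each $\Theta_i$ is a sum of $a$-th roots of unity, with $P_\gam$ terms in total. The $b$-th cyclotomic polynomial is irreducible over the $a$-th cyclotomic field, so all the $\Theta_i$ are equal. As $P_\gam < b$, one of them is an empty sum, and so they all vanish. A vanishing sum of $a$-th roots of unity has a number of terms divisible by $a$. Hence $a \mid P_\gam$, which is false.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thmE}]
Parts (a) and (b) have been proved. Let $\Lam$ be a solution of either kind. For $i \leq 3$, the set of active labels of channel $i$ is invariant under $w_i = k v_i$ and under $k\Z^{d-3}$, by \eqref{eqInv}. By Lemma \ref{lemAct2} it is therefore nonempty at every point.

By the same lemma, the label of channel $6$ is active at some point $n_0$. Fix an ordering of the labels. For $n \in \Z^2$, let $f_i(\ell_i(n))$ be the first label of channel $i$ that is active at $n_0 + kn$. This defines three functions on $\Z$.

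By (i), their values at any three integers with sum zero form a legal or an entirely idle triple. By (iii), $f_1(0)$ is not idle. Hence $f_2$ and $f_3$ are never idle, and then neither is $f_1$. Each of the channels $4$ and $5$ has its label active somewhere on $n_0 + k\Z v_1$. By (ii), the difference $\alpha_1 - \alpha_2$ takes a value in $Y_4$ and a value in $Y_5$, so it is not constant. By Lemma \ref{lemRule}, none of the $f_i$ is periodic.

Now let $((x,y,n'),\xi,c)$ be a period of $\Lam$. Multiplying it by $kN$, we see that the sets of active labels of the first three channels are invariant under $kN(x,y,n')$, and hence under $kN(x,y,0)$. So $N \ell_i(x,y)$ is a period of $f_i$. It must be zero for each $i$, whence $x=y=0$.
\end{proof}

We record two further features of the construction, for use in Section \ref{secS}. Write $\widehat\Gam = \T^{d-1} \times \Z_N$, and denote by $E_*$ the set in the activation test of channel $6$.
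\begin{enumerate}
\item[(d)] Each set $E$ is a finite union of rational polytopes. It depends on $\theta \in \T^{d-1}$ only through $\dotprod{\theta}{w}$, for some integer vector $w$ with nonzero first coordinate. If $E \neq E_*$ we may take $w \in k\Z^{d-1}$, while $E_*$ depends only on the first coordinate of $\theta$.
\item[(e)] Let $H \subset \Z_N$ be the subgroup where $\xi = 0$ and $c_4=c_5=c_6=0$. The average of $\1_{\Lam[0]}$ over $H$ depends on $n$ only through $x \bmod N$. The sets $E_0$ and $E_*$ are contained in $\T^{d-1} \times H^\perp$.
\end{enumerate}

\section{Strongly aperiodic tiles}
\label{secT}

In this section we place all the systems in $\Z^d$, each with its own storage direction, and we prove Theorem \ref{thmT}.

\subsection{}
We denote the coordinates in $\Z^d$ by $(x,y_1,\dots,y_{d-1})$, with indices taken modulo $d-1$. We map $\Z^d$ onto the group $\Gam_j$ of the $j$-th system as follows. The first two coordinates of $n$ are $x$ and $y_{j-1}$, the coordinate in $\Z_{N_j}$ is $y_j \bmod N_j$, and the remaining $y_i$ form $n'$.

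Let $\Lam^j[\zeta] \subset \Z^d$ be the preimage of the set $\Lam[\zeta]$ of the $j$-th system, and put
\[
\Lam^j = \Lam^j[0], \qquad \Lam^* = \bigcap_{j=1}^{d-1} \Lam^j.
\]
Let $B_j$ be as in \eqref{eqB}, in the direction of $y_j$. It is a lift of the tile of the graph test. We put $B^j = \sum_{i \neq j} B_i$, and we call $\Lam + B^j$ the \emph{$j$-th shadow} of a set $\Lam \subset \Z^d$.

\begin{lem}
\label{lemSh1}
If each shadow of $\Lam \subset \Z^d$ is the preimage of a tiling solution or of a spectral solution of the corresponding system, then $\Lam$ has no nonzero period.
\end{lem}

\begin{proof}
A period of $\Lam$ is a period of each shadow. By Theorem \ref{thmE}(c), its coordinates $x$ and $y_{j-1}$ vanish for every $j$.
\end{proof}

\begin{lem}
\label{lemSh2}
For each $j$ we have $\Lam^* \oplus B^j = \Lam^j[\zeta]$ for some $k_j\Z^2$-periodic function $\zeta$.
\end{lem}

\begin{proof}
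Fix $x$. If $x \bmod P \notin X_i$, then by Theorem \ref{thmE}(b) the condition defining $\Lam^i$ has the form $y_i \in W_i(x)$. Here $W_i(x) \subset \Z$ depends only on $x \bmod N_i$, and it tiles $\Z$ with $B_i$.

Suppose that $x \bmod P \in X_j$. Then this description applies to all $i \neq j$. Let $\zeta(x,y)$ be the unique element $b$ of $B_{j-1}$, regarded as an integer, for which $y - b \in W_{j-1}(x)$. Adding $B^j$ removes the conditions on $y_i$ for $i \neq j$, and replaces $y_{j-1}$ by $y_{j-1} - \zeta(x,y_{j-1})$ in the condition defining $\Lam^j$. Every point obtained has just one representation.

Suppose that $x \bmod P \notin X_j$, and put $\zeta(x,y) = 0$. There is at most one $l$ with $x \bmod P \in X_l$. If there is one, then $y_l$ occurs only in the condition defining $\Lam^l$, and adding $B_l$ removes this condition. Adding the other $B_i$, $i \neq j$, leaves only the condition $y_j \in W_j(x)$. Again the sum is direct.

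The function $\zeta$ is $N_{j-1}\Z^2$-periodic, and $N_{j-1}$ divides $k_j$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thmT}]
Lift each tile $F$ of the $j$-th system to a set $\widetilde F \subset \Z^d$, using $B_j$ for the graph test. Let $F_1, \dots, F_r$ be a list of all the sets $\widetilde F + B^j$, for all $j$. By Lemma \ref{lemSh2} and Theorem \ref{thmE}(a), these sums are direct, and $\Lam^* \oplus F_l = \Z^d$ for every $l$. All the $F_l$ have $\prod N_j/S_j$ elements.

Conversely, let $A \oplus F_l = \Z^d$ for every $l$. Then the $j$-th shadow of $A$ tiles with each $\widetilde F$. In particular it tiles with $B_j$, so it has the period $N_j \be_j$ and is the preimage of a tiling solution. By Lemma \ref{lemSh1}, $A$ has no nonzero period.

It remains to merge the $F_l$ into one tile. Cut $[0,1]^d$ into congruent slabs $Q_1, \dots, Q_r$, and let $\Om'$ be the interior of $\bigcup_l (F_l + Q_l)$. Let $w_1, \dots, w_{2d+1}$ be the vector $-u$ and the vectors $u \pm \be_i$, where $u \in \Z^d$ is very long. They generate $\Z^d$ as a semigroup.

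Choose small rational open boxes $R_1, \dots, R_{2d+1}$ of equal volume, no two of which are translates of each other, with disjoint closures in the interior of $Q_1$. Form $\Om$ as in \eqref{eqCav}, with the cavities $f + R_i$ and the keys $f + w_i + R_i$, where $f \in F_1$. By looking at each part of the unit cube separately, we see that a set $A \subset \Z^d$ is a tiling by $\Om$ if and only if $A \oplus F_l = \Z^d$ for every $l$. So $\Lam^*$ is a tiling.

Let $A \subset \R^d$ be any tiling by $\Om$. We may assume that $0 \in A$, and we put $A_0 = A \cap \Z^d$. Let $a \in A_0$ and $f \in F_1$. The cavity $a + f + R_i$ meets some other translate $\Om + a'$, and $a' - a \notin \Om - \Om$. By Lemma \ref{lemCav} we have $a' + f' + w_i = a + f$ for some $f' \in F_1$. In particular $a' \in A_0$. Thus $A_0 + F_1$ is closed under subtraction of each $w_i$, and so $A_0 \oplus F_1 = \Z^d$.

For each $l$ the function $g = 1 - \1_{A_0} \ast \1_{F_l}$ is nonnegative, since the translates of $\Om$ do not overlap. We also have $\1_{F_1} \ast g = |F_1| - |F_l| = 0$. Hence $g = 0$. So $A_0$ is already a tiling by $\Om$, which means that $A = A_0$, and $A$ has no nonzero period.

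After dilation by a suitable integer, $\Om$ becomes a set of the form $F + [0,1]^d$, and the dilate of $\Lam^*$ is a tiling of $\Z^d$ by $F$.
\end{proof}

\section{Strongly aperiodic spectral sets}
\label{secS}

In this section we prove Theorem \ref{thmS}. We first construct a set $\Om_0 \subset \T^d$ which has $\Lam^*$ as a spectrum, and none of whose spectra in $\Z^d$ has a nonzero period. Then we pass to $\R^d$.

\subsection{}
Let $\theta = (\theta_0, \theta_1, \dots, \theta_{d-1})$ be the coordinates in $\T^d$ dual to $(x,y_1,\dots,y_{d-1})$. For $j \geq 1$ we write
\[
\theta_j = (\kappa_j + u_j)/N_j, \quad \kappa_j \in \Z_{N_j}, \quad 0 \leq u_j < 1.
\]
Let $\theta^{(j)} \in \widehat\Gam_j$ be the point obtained from $\theta$ by replacing $\theta_j$ with $\kappa_j$. We put $\rho_j = S_j/N_j$ and $\rho = \prod \rho_j$.

For each system we divide $[0,1)$ into $Q$ equal intervals, called \emph{layers}, and attach a subset of $\widehat\Gam_j$ to each layer. The first layers carry the sets $E$ of the tests other than $E_*$, one each. The next layer, denoted by $J_j$, carries $E_0$. Each of the remaining layers, whose union we denote by $I_j$, carries a translate $E_0 + (0,\kappa)$. Define
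\[
\Om^j = \{\theta \in \T^d : \theta^{(j)} \text{ lies in the set attached to the layer of } u_j\}.
\]
By \eqref{eqLay} and Theorem \ref{thmE}(a), $\Lam^j$ is a spectrum for $\Om^j$, and $m(\Om^j) = \rho_j$.

When $u_j \in I_j$, membership in $\Om^j$ depends only on $\theta_j$. Let $V_j \subset \T$ be the interior of the set of those values $\theta_j$ which are allowed in this range.

\begin{lem}
\label{lemV}
If $Q$ is large, the translates can be chosen so that $V_j - V_j \supset \T \setminus Z_j$.
\end{lem}

\begin{proof}
The set $V_j$ is invariant under $S_j^{-1}\Z$. So by symmetry it is enough to obtain the differences $(\kappa + u)/N_j$ with $\kappa \in \Z_{N_j}$ and $0 < u \leq \frac12$.

Let the $l$-th layer, if it lies in $I_j$, carry the translate by $\kappa(l)$. If $\kappa(l+i) - \kappa(l) = \kappa$, then we obtain all the differences with this $\kappa$ and with $|u - i/Q| < 1/Q$. It therefore suffices to solve this equation for every $\kappa$ and every $1 \leq i \leq \lceil Q/2 \rceil$. Choose the $\kappa(l)$ independently and uniformly at random. For fixed $i$, the differences $\kappa(l+i) - \kappa(l)$ are independent and uniform, and there are at least $Q/2 - O(1)$ of them. The probability of failure is at most $Q N_j (1 - 1/N_j)^{Q/2 - O(1)}$, which tends to zero.
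\end{proof}

\subsection{}
We fix such a choice for each $j$, and let $\Om^\flat = \bigcap_j \Om^j$.

\begin{lem}
\label{lemFlat}
We have $m(\Om^\flat) = \rho$, and $\Lam^*$ is a spectrum for $\Om^\flat$.
\end{lem}

\begin{proof}
Let $G_i$ be the finite group of translations by multiples of $1/N_i$ in the coordinates $\theta_0$ and $\theta_i$. If $j \neq i$ then $N_i \mid k_j$, so by (d) the set $\Om^j$ is invariant under $G_i$. In particular, every $\Om^j$ is invariant under the translation of $\theta_0$ by $1/P$.

By Theorem \ref{thmE}(b), the part of $\Lam^i$ where $x \bmod P \notin X_i$ is invariant under the lattice $G_i^\perp$. Hence $G_i^\perp \subset \Lam^i - \Lam^i$. By orthogonality, the Fourier coefficients of $\1_{\Om^i}$ vanish on $G_i^\perp \setminus \{0\}$, so the average of $\1_{\Om^i}$ over $G_i$ is the constant $\rho_i$. Averaging $\prod \1_{\Om^j}$ over each $G_i$ in turn gives $m(\Om^\flat) = \rho$.

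Fix $r \in \Z_P$. Let $C_r$ be the Fourier projection onto the frequencies with $x \equiv r \pmod P$. It commutes with every $A_i := \1_{\Om^i}$. So if we put $\Pi_i = \Pi_{\Lam^i} C_r$, then by \eqref{eqPars},
\[
A_i \Pi_i A_i = \rho_i A_i C_r.
\]
Choose $l$ such that $r \notin X_i$ for all $i \neq l$. For these $i$ the operator $\Pi_i$ is a linear combination of translations from $G_i$, and so it commutes with $A_j$ for all $j \neq i$. Writing $A = \prod A_i$, we get
\[
A \Big( \prod_i \Pi_i \Big) A = A \Big( \prod_{i \neq l} \Pi_i \Big) (A_l \Pi_l A_l) A = \rho_l \, A \Big( \prod_{i \neq l} \Pi_i \Big) A.
\]
The other factors are removed one at a time in the same way. This leaves $A \Pi_{\Lam^*} C_r A = \rho A C_r$. Summing over $r$ gives \eqref{eqPars}.
\end{proof}

\subsection{}
The sets $E_*$ were left out so far, because they are not invariant under the translation of $\theta_0$ by $1/P$. We now insert them in places where they do not meet one another. Consider the pairwise disjoint blocks
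\[
\mathcal{B}_j = \{\theta \in \T^d : u_j \in J_j, \text{ and } u_i \in I_i \text{ for all } i \neq j\}.
\]
Let $\Om_0$ coincide with $\Om^\flat$ outside the blocks. In $\mathcal{B}_j$, let it be the set
\[
\Om_{0,j} = \{\theta : u_j \in J_j, \ \theta^{(j)} \in E_*\} \cap \bigcap_{i \neq j} \{\theta : \theta_i \in V_i\}.
\]
Since $m(E_*) = m(E_0)$, and $E_*$ depends only on $\theta_0$ and $\kappa_j$, we still have $m(\Om_0) = \rho$.

\begin{lem}
\label{lemComp}
The set $\Lam^*$ is a spectrum for $\Om_0$.
\end{lem}

\begin{proof}
Let $g_j$ be the average of $\1_{\Lam^j}$ over the subgroup $H_j$ from (e), acting on $y_j \bmod N_j$. It depends only on $x$ and $y_j$ modulo $N_j$. Put $g = \prod g_j$, and
\[
\mathcal{Z}_j = \{\theta : u_j = 0, \ \kappa_j \notin H_j^\perp\}.
\]
If a bounded function is $N_j$-periodic in $y_j$ and has zero average over $H_j$, then its distribution $K$ is supported in $\mathcal{Z}_j$. This applies to $\1_{\Lam^j} - g_j$.

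We claim that $K_{\Lam^*} - K_g$ is supported in $\bigcup \mathcal{Z}_j$. Restrict to the frequencies with $x \equiv r \pmod P$, and choose $l$ as in the previous proof. Expand $\prod \1_{\Lam^i} - \prod g_i$ as a telescoping sum, replacing the $l$-th factor first. Each term has one factor $\1_{\Lam^j} - g_j$, and its other factors do not depend on $y_j$. This proves the claim.

Let $\theta \in \Om_{0,j}$ and $\theta' \in \Om_0$. If they have the same $u_i$, then this value lies in $I_i \cup J_i$, and (e) shows that $\kappa_i - \kappa'_i \in H_i^\perp$. So $\theta' - \theta \notin \bigcup \mathcal{Z}_i$. Both sets are open up to null sets, and hence
\begin{equation}
\label{eqRed}
\1_{\Om_0} \Pi_{\Lam^*} \1_{\Om_{0,j}} = \1_{\Om_0} \Pi_g \1_{\Om_{0,j}}.
\end{equation}
The operator $\Pi_g$ is a linear combination of translations that preserve all the $u_i$. Thus $\Pi_{\Lam^*}$ has no matrix entries between $\Om_{0,j}$ and the rest of $\Om_0$. On the part of $\Om_0$ outside the blocks, the required identity follows from Lemma \ref{lemFlat}.

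It remains to treat a single $\Om_{0,j}$. Let $A'_1, \dots, A'_{d-1}$ be the indicator functions of the $d-1$ sets whose intersection defines it. By \eqref{eqLay} we have $A'_i \Pi_{\Lam^i} A'_i = \rho_i A'_i$. As in \eqref{eqRed}, we may replace $\Pi_{\Lam^i}$ here by $\Pi_{g_i}$. For $i \neq j$, the function $A'_i$ depends only on $\theta_i$, so it commutes with $\Pi_{g_l}$ for all $l \neq i$. Therefore
\[
\1_{\Om_{0,j}} \Pi_g \1_{\Om_{0,j}} = A'_j \Pi_{g_j} \Big( \prod_{i \neq j} A'_i \Pi_{g_i} A'_i \Big) A'_j = \rho \, \1_{\Om_{0,j}}.
\]
This gives \eqref{eqPars} for $\Om_0$.
\end{proof}

\subsection{}

\begin{lem}
\label{lemSound}
No spectrum $\Lam \subset \Z^d$ of $\Om_0$ has a nonzero period.
\end{lem}

\begin{proof}
Put $h = \1_\Lam - \rho$. By Lemma \ref{lemGap}, $K_h$ vanishes in $V - V$ for every open set $V \subset \Om_0$.

First take $V = \T \times \prod V_i$. By Lemma \ref{lemV}, $K_h$ is supported in $\bigcup_i \{\theta_i \in Z_i\}$. By Lemma \ref{lemZero}, the convolution of $h$ with all the $\1_{B_i}$ vanishes. As $\rho \prod |B_i| = 1$, this says that
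\[
\Lam \oplus B_1 \oplus \dots \oplus B_{d-1} = \Z^d.
\]
So the shadow $\Lam_j = \Lam \oplus B^j$ has the period $N_j \be_j$, and it is the preimage of a set $\Lam'_j \subset \Gam_j$.

Next, let $E$ belong to one of the tests of the $j$-th system. Let $J$ be its layer, where $J = J_j$ if $E = E_*$, and let $\widetilde E$ be the interior of $\{\theta : u_j \in J, \ \theta^{(j)} \in E\}$. In the case $E = E_0$ we use the first layer that carries it. By construction, $\Om_0$ contains the open set
\[
V = \widetilde E \cap \bigcap_{i \neq j} \{\theta_i \in V_i\}.
\]
We claim that $V - V$ contains every point $\theta \in \widetilde E - \widetilde E$ such that $\theta_i \notin Z_i$ for all $i \neq j$.

Indeed, write $\theta = \theta' - \theta''$ with $\theta',\theta'' \in \widetilde E$, and write $\theta_i = v'_i - v''_i$ with $v'_i, v''_i \in V_i$. By (d), any translation of the coordinates $\theta_i$, $i \neq j$, can be compensated by a translation of $\theta_0$ so as to preserve $\widetilde E$. Apply to both $\theta'$ and $\theta''$ a translation of this kind that takes each $\theta''_i$ to $v''_i$. Then both points are moved into $V$, which proves the claim.

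Now Lemma \ref{lemZero} shows that $K_{\Lam_j} = \rho_j \delta_0$ in $\widetilde E - \widetilde E$. By Lemma \ref{lemGap} we get $\1_{\widetilde E} \Pi_{\Lam_j} \1_{\widetilde E} = \rho_j \1_{\widetilde E}$. We apply this, together with \eqref{eqLay}, to the functions $f$ such that $f_u$ is a fixed element of $L^2(E)$ for $u \in J$ and is zero otherwise. Since $m(E) = \rho_j$, we find that $\Lam'_j$ is a spectrum for $E$.

So $\Lam'_j$ is a spectral solution for every $j$, and Lemma \ref{lemSh1} applies.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thmS}]
We regard $\Om_0$ as a finite union of closed rational polytopes in $[0,1]^d$, and let $\Om'$ be its interior. Choose $d$ small rational open boxes $R_i$ of equal volume, no two of which are translates of each other, with disjoint closures in $\Om'$. Form $\Om$ as in \eqref{eqCav}, with the keys $R_i - \be_i$. Modulo $\Z^d$ this is again the set $\Om_0$. So a subset of $\Z^d$ is a spectrum for $\Om$ if and only if it is a spectrum for $\Om_0$. In particular $\Om$ is spectral, by Lemma \ref{lemComp}.

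By Lemma \ref{lemSound}, it only remains to show that every spectrum $\Lam \subset \R^d$ of $\Om$ lies in a translate of $\Z^d$.

Fix $i$. The open set $\Om - R_i$ does not contain the origin. By Lemma \ref{lemCav}, each of its points other than $-\be_i$ belongs to $\Om - \Om$. So by Lemma \ref{lemGap}, the restriction of $K_\Lam$ to $\Om - R_i$ is supported at the single point $-\be_i$. The product of $K_\Lam$ with a smooth, compactly supported function has a bounded Fourier transform, since $\Lam$ is uniformly discrete. Hence no derivatives occur, and $K_\Lam = c \, \delta_{-\be_i}$ in $\Om - R_i$ for some constant $c$.

It follows that for every $\psi \in C_c^\infty(R_i)$,
\[
\sum_{\lam \in \Lam} \widehat\psi(\lam) e_\lam(z) = (K_\Lam \ast \psi)(z) = c \, \psi(z + \be_i), \quad z \in \Om,
\]
and the series converges uniformly. The right hand side is supported in the key $R_i - \be_i$, which is a part of $\Om$. Taking the inner product with $e_\lam$ in $L^2(\Om)$ gives
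\[
m(\Om) \, \widehat\psi(\lam) = c \, e(\dotprod{\lam}{\be_i}) \, \widehat\psi(\lam), \quad \lam \in \Lam.
\]
For each $\lam$ we can choose $\psi$ with $\widehat\psi(\lam) \neq 0$. Thus $e(\dotprod{\lam}{\be_i})$ has the same value for all $\lam \in \Lam$. As this holds for every $i$, we obtain $\Lam - \Lam \subset \Z^d$, and the theorem is proved.
\end{proof}

\end{document}
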